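\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Lloc}{\mathbf{L}^1_{\mathrm{loc}}}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{The Broadwell Model with Large Data:\\ Relaxation Representation and Fluid Dynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\let\thefootnote\relax\footnote{\emph{2020 Mathematics Subject Classification.} 35L65, 35Q20, 76P05, 82C40.}}
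{\let\thefootnote\relax\footnote{\emph{Key words.} Broadwell model, fluid dynamic limit, past-time average, hyperbolic system with relaxation, compensated compactness.}}

\begin{abstract}
We prove that solutions of the one-dimensional Broadwell model converge, along a subsequence and for all times, to a weak solution of the associated Euler system as the mean free path tends to zero. The initial data may be arbitrarily large, discontinuous and out of equilibrium, and they may contain vacuum. No bound on the solutions is assumed. The proof adjoins to the model an exponential average over past times whose rate follows the solution. This average satisfies a relaxation system. We use that system to derive, from the H-theorem alone, a uniform bound on the production of an infinite family of entropies, and we conclude by compensated compactness.
\end{abstract}

\section{Introduction}

\subsection{The Broadwell model}
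We study the discrete velocity Boltzmann equation
\begin{align}
&D_\pm f_\pm=\ep^{-1}Q,\qquad k\,\partial_t f_0=-\ep^{-1}Q,\qquad x\in\R,\ t>0,\label{eq:B}\\
&\mbox{where}\qquad D_\pm=\partial_t\pm\partial_x,\qquad Q=f_0^2-f_+f_-.\notag
\end{align}
The unknown $f=(f_+,f_0,f_-)$ lists the densities of particles whose velocity along the $x$-axis is $1$, $0$ and $-1$, and $\ep>0$ is proportional to the mean free path. Broadwell's six-velocity gas \cite{Broadwell} corresponds to $k=2$, and the planar four-velocity gas to $k=1$. Both values are allowed below.

\subsection{Background and motivation}
As $\ep\to0$, one expects collisions to enforce $Q=0$. The two conservation laws contained in \eqref{eq:B} then become a closed system, the Euler system of the model:
\begin{equation}\label{eq:E}
\partial_t(f_\pm+kf_0)\pm\partial_xf_\pm=0,\qquad f_0=\sqrt{f_+f_-}.
\end{equation}
For $k=2$, in terms of $\rho=f_++4f_0+f_-$ and $\rho u=f_+-f_-$, it reads
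\[
\partial_t\rho+\partial_x(\rho u)=0,\qquad
\partial_t(\rho u)+\partial_x\Big(\frac\rho3\big(2\sqrt{1+3u^2}-1\big)\Big)=0.
\]
The passage from \eqref{eq:B} to \eqref{eq:E} is the classical test case for the derivation of compressible gas dynamics from binary collisions. Our purpose is to justify it for general data and for all times.

Caflisch and Papanicolaou \cite{CP} proved convergence for as long as the Euler solution is smooth. Xin \cite{Xin} treated piecewise smooth solutions with weak noninteracting shocks, and Liu and Xin \cite{LX} treated boundary layers. Slemrod and Tzavaras \cite{ST} obtained Riemann solutions from a self-similar modification of \eqref{eq:B}, in which $\ep$ is replaced by $\ep t$. For the Boltzmann equation itself, convergence to Riemann solutions of small strength is proved in \cite{HWWY,CKK}. To our knowledge, the limit for general large data has remained open.

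The natural tool for large data is compensated compactness \cite{Tartar79,DiPerna,Serre86}. It has been applied to relaxation limits with a scalar equilibrium equation \cite{CLL}, to approximations with invariant regions \cite{Serre00,BB}, and to models with an additional energy estimate for derivatives \cite{Tzavaras}. For \eqref{eq:B} there are two obstacles. The method needs many entropies, and the H-theorem controls only one. Moreover, no $\mathbf{L}^\infty$ bound uniform in $\ep$ is available for large data. Chen and Perepelitsa \cite{ChenP} overcame similar obstacles for the Navier-Stokes equations, where viscosity provides gradient estimates. The system \eqref{eq:B} has no smoothing effect.

Our starting point is an idea from traffic flow. Du, Huang, Scott and Shen \cite{DHSS}, building on Bressan and Shen \cite{BS}, studied a conservation law driven by an average of the density over earlier times. For an exponential weight, they treated the average as a new unknown solving a transport equation with relaxation. They then obtained uniform estimates from logarithmic variables and the monotonicity of the relaxation term. The Broadwell model contains no average, so we introduce one and use it in the same way.

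\subsection{Assumptions on the data}
Let $\ep$ run through a sequence in $(0,1]$ tending to zero. Boltzmann's entropy is
\[
\cH(f)\doteq\ell(f_+)+2k\,\ell(f_0)+\ell(f_-),\qquad \ell(r)\doteq r\log r-r+1\ge0.
\]

\noindent\textbf{Assumption 1.} \textit{Each initial datum $f^{\ep,\mathrm{in}}$ is nonnegative and belongs to $\mathbf{L}^\infty(\R)$. Its norm may depend on $\ep$.}

\vspace{4pt}\noindent
\textbf{Assumption 2.} \textit{The functions $\cH(f^{\ep,\mathrm{in}})$ are bounded in $\Lloc(\R)$, and $f^{\ep,\mathrm{in}}\rightharpoonup f^{\mathrm{in}}$ weakly in $\Lloc(\R)$.}

\vspace{4pt}
Any fixed nonnegative bounded datum satisfies both assumptions. We write $f^\ep$ for the global solution of \eqref{eq:B} with datum $f^{\ep,\mathrm{in}}$. We call a solution \emph{regular} if, on each strip $[0,T]\times\R$, it is $\mathbf{C}^1$, bounded together with its first derivatives, and bounded below by a positive constant. These bounds may depend on $\ep$. Regularity only serves to justify computations.

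\subsection{Main results}
Extend $f_\pm$ to negative times by free transport, $f_\pm(t,x)=f_\pm(0,x\mp t)$. Define the past-time average of a function $g$ by
\begin{equation}\label{eq:avg}
\hat g(t,x)\doteq\frac{\int_0^\infty g(t-\tau,x)\,\varpi\,d\tau}{\int_0^\infty\varpi\,d\tau},
\qquad
\varpi\doteq\exp\Big(-\frac1\ep\int_{t-\tau}^t(1+f_++f_-)(t',x)\,dt'\Big),
\end{equation}
and put
\[
p_\pm\doteq\hat f_\pm,\qquad P\doteq1+p_++p_-.
\]
We shall see that these averages satisfy the relaxation system
\begin{equation}\label{eq:relax}
\ep\,\partial_tp_\pm=P(f_\pm-p_\pm),\qquad \ep D_\mp\log P=2(f_\pm-p_\pm).
\end{equation}
Thus both partial derivatives of $P$ are explicit, although we average in time only. The first result bounds the relaxation terms in \eqref{eq:relax}.

\begin{theorem}\label{thm:relax}
Let Assumptions 1 and 2 hold and let the solutions $f^\ep$ be regular. For every compact $K\subset(0,\infty)\times\R$ there is a constant $C$, independent of $\ep$, such that
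\[
\iint_KP\log P\,dxdt\le C,\qquad
\sum_\pm\iint_KP^{-1/2}(f_\mp+p_\mp)\big(\sqrt{f_\pm}-\sqrt{p_\pm}\big)^2dxdt\le C\ep.
\]
\end{theorem}

The second result extends entropies of \eqref{eq:E} to functions of the five variables $(f,p)=(f_+,f_0,f_-,p_+,p_-)$. It applies to the class of \emph{tame} entropy pairs defined in Section~\ref{sub:tame}.

\begin{theorem}\label{thm:production}
Let $(\eta,\phi)$ be a tame entropy pair. There is a bounded continuous map $\mathbf E:[0,\infty)^5\to\R^2$ such that
\[
\mathbf E(f,p)=(\eta,\phi)(f_+,f_-)\qquad\text{whenever } f_0=\sqrt{f_+f_-}\text{ and }p_\pm=f_\pm>0,
\]
and such that, under the hypotheses of Theorem~\ref{thm:relax}, $\operatorname{div}_{t,x}\mathbf E(f^\ep,p^\ep)$ is bounded in $\Lloc((0,\infty)\times\R)$ uniformly in $\ep$.
\end{theorem}

These estimates lead to the fluid dynamic limit, which is the principal result of the paper.

\begin{theorem}\label{thm:limit}
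Let Assumptions 1 and 2 hold. There are a subsequence and a nonnegative function $f\in\Lloc([0,\infty)\times\R)$ with the following properties.
\begin{enumerate}
\item[(i)] $f^\ep_0\to f_0$ strongly and $f^\ep_\pm\rightharpoonup f_\pm$ weakly in $\Lloc([0,\infty)\times\R)$. The convergence of $f^\ep_\pm$ is strong in $\mathbf{L}^1$ on every bounded measurable set disjoint from $\{f_\pm>0,\ f_\mp=0\}$.
\item[(ii)] $f$ is a global weak solution of \eqref{eq:E}. That is, $f_0=\sqrt{f_+f_-}$ almost everywhere, and for all $\varphi\in\mathbf{C}^1_{\mathrm c}([0,\infty)\times\R)$,
\[
\int_0^\infty\!\!\int_\R(f_\pm+kf_0)\partial_t\varphi\pm f_\pm\partial_x\varphi\,dxdt
+\int_\R(f^{\mathrm{in}}_\pm+kf^{\mathrm{in}}_0)\varphi(0,x)\,dx=0.
\]
\item[(iii)] For all $x_1<x_2$ and almost every $0<t<(x_2-x_1)/2$,
\[
\int_{x_1+t}^{x_2-t}\cH(f(t,x))\,dx\le\limsup_{\ep\to0}\int_{x_1}^{x_2}\cH(f^{\ep,\mathrm{in}})\,dx.
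\]
\end{enumerate}
\end{theorem}

In contrast with \cite{CP,Xin,LX}, no Euler solution is given in advance, and nothing is assumed about the number, strength or interaction of shocks.

The set excluded in (i) is where the gas consists of a single beam. It cannot be dispensed with under our assumptions, because $f^\ep=(2+\sin((x-t)/\ep),0,0)$ solves \eqref{eq:B}. We do not prove that the limit is unique, and we obtain the entropy inequality only in the integrated form (iii).

\subsection{Organization of the paper}
Section~\ref{sec:relax} derives \eqref{eq:relax} and proves Theorem~\ref{thm:relax}. The extended entropies of Theorem~\ref{thm:production} are built in Section~\ref{sec:production}. In Section~\ref{sec:limit} we construct two families of tame entropies and use them to prove Theorem~\ref{thm:limit}. Section~\ref{sec:final} lists the questions that remain.

\section{Relaxation representation and uniform estimates}\label{sec:relax}

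We omit the superscript $\ep$ and write
\[
n\doteq f_++f_-,\qquad s\doteq\sqrt{f_+f_-},\qquad \delta\doteq f_0-s.
\]
The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of $\ep$ and of the point considered, and $A\asymp B$ means $A\lesssim B\lesssim A$.

\subsection{Bounds from the H-theorem}\label{sub:H}
We use a theorem of Crandall and Tartar; see \cite{Tartar08} and also \cite{Beale}. It states that nonnegative bounded data generate a unique global nonnegative solution of \eqref{eq:B}, whose supremum on $[0,T]\times\R$ is bounded in terms of $\ep$, $T$ and the supremum of the data.

Mollifying the data and adding a small positive constant produces regular solutions. For fixed $\ep$, Gr\"onwall's inequality shows that they converge boundedly in $\mathbf{C}([0,T];\Lloc)$ to the original solution. Hence for each $\ep$ there is a regular solution $\tilde f^\ep$ with
\[
\sup_{t\le1/\ep}\int_{|x|\le1/\ep}|\tilde f^\ep-f^\ep|+|\cH(\tilde f^\ep)-\cH(f^\ep)|\,dx\le\ep.
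\]
It therefore suffices to prove Theorem~\ref{thm:limit} for regular solutions. These satisfy
\[
\partial_t\cH(f)+\partial_x\big(\ell(f_+)-\ell(f_-)\big)=-\ep^{-1}Q\log(f_0^2/s^2)\le-4\ep^{-1}\delta^2 .
\]
Integration over a trapezoid gives
\begin{equation}\label{eq:H}
\int_{x_1+t}^{x_2-t}\cH(f(t,x))\,dx+\frac4\ep\int_0^t\!\int_{x_1+t'}^{x_2-t'}\delta^2\,dxdt'\le\int_{x_1}^{x_2}\cH(f^{\ep,\mathrm{in}})\,dx.
\end{equation}

It will be important to forget the sign of the collision term. Fix $T>0$. A family of regular triples on $[0,T]\times\R$ is called \emph{admissible} if
\begin{equation}\label{eq:adm}
\ep D_\pm f_\pm=-k\ep\,\partial_tf_0=q,\qquad\text{where } q\equiv Q\text{ or }q\equiv-Q,
\end{equation}
and if $\cH(f)$ and $\ep^{-1}\delta^2$ are bounded in $\Lloc((0,T)\times\R)$. By \eqref{eq:H}, our solutions form an admissible family. We prove Theorems~\ref{thm:relax} and~\ref{thm:production} on $(0,T)\times\R$ for all admissible families.

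A quantity is called \emph{negligible} if its $\mathbf{L}^1$ norm on each compact subset of $(0,T)\times\R$ is $O(\ep)$. For example, $\delta^2$ is negligible.

\begin{proposition}[Time reversal]\label{prop:rev}
Let $\Gamma$ be a continuous function on $(0,\infty)^3$. Suppose that to every admissible family there correspond functions $Z\ge0$ such that
\[
\iint\varphi Z\le\iint\varphi\,q\,\Gamma(f)+O(\ep)\qquad\text{for each }0\le\varphi\in\mathbf{C}^1_{\mathrm c}((0,T)\times\R).
\]
Then $Z$ is negligible for every admissible family.
\end{proposition}

\begin{proof}
If $f$ is admissible, then so is $f(T-t,-x)$, with source $-q(T-t,-x)$. Apply the hypothesis to this family with the test function $\varphi(T-t,-x)$. Since the left side is nonnegative, we obtain $\iint\varphi\,q\,\Gamma(f)\le O(\ep)$.
\end{proof}

Two elementary facts are used repeatedly. For $A,B>0$,
\begin{equation}\label{eq:el1}
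(\sqrt A-\sqrt B)^2\asymp\frac{(A-B)^2}{A+B}\asymp(A+B)\min\{1,|\log(A/B)|\}^2.
\end{equation}
Also $|q|=2\min\{s,f_0\}|\delta|+\delta^2$, so that
\begin{equation}\label{eq:el2}
|\Xi|\lesssim1\ \text{ and }\ \min\{s,f_0\}^2\,\Xi^2\lesssim Z
\quad\Longrightarrow\quad |q\,\Xi|\lesssim|\delta|Z^{1/2}+\delta^2.
\end{equation}

\subsection{Reformulation as a relaxation system}
Consider an admissible family, extended to $t<0$ by free transport. Since $D_+f_+=D_-f_-$, there is a $\mathbf{C}^1$ function $N$ on $(-\infty,T]\times\R$ with
\[
\partial_tN=1+n,\qquad\partial_xN=f_--f_+,\qquad\text{and so}\qquad D_\mp N=1+2f_\pm.
\]
The weight in \eqref{eq:avg} is $\varpi=\exp\big((N(t-\tau,x)-N(t,x))/\ep\big)\le e^{-\tau/\ep}$. Put
\[
I[g]\doteq\ep^{-1}\int_0^\infty g(t-\tau,x)\,\varpi\,d\tau.
\]
Then $I[1+n]=-\int_0^\infty\partial_\tau\varpi\,d\tau=1$. Hence $I[1]=1/P$ and $\hat g=PI[g]$. Differentiation gives
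\[
\ep\,\partial_tI[g]=g-(1+n)I[g],\qquad \ep D_\mp I[1]=2I[f_\pm]-2f_\pm I[1].
\]
This proves \eqref{eq:relax}, together with
\begin{equation}\label{eq:relax2}
\ep\,\partial_t\hat s=P(s-\hat s),\qquad \ep\,\partial_t\log P=1+n-P=\sum_\pm(f_\pm-p_\pm).
\end{equation}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:CS}
\hat s\le\sigma\doteq\sqrt{p_+p_-}\le P.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:relax}}
We divide the proof into five steps. Throughout, $\varphi$ is a nonnegative test function on $(0,T)\times\R$.

\vspace{4pt}\noindent
\textbf{Step 1 (Integrability of $P$).}
Treating the cases $P\ge2+2n$ and $P<2+2n$ separately, we find
\[
\frac\ep2\,\partial_t\log^2P=(1+n-P)\log P\le-\frac12P\log P+(1+n)\log(2+2n).
\]
Testing with $\varphi^2$ gives
\[
\frac12\iint\varphi^2P\log P\le C+\ep\iint\varphi|\partial_t\varphi|\log^2P.
\]
Since $\log^4P\lesssim P\log P$, the last term is absorbed by Young's inequality. Thus $P\log P$ is bounded in $\Lloc$.

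Consequently, if $|X|\lesssim P+n+f_0$, then $\iint\varphi\,\ep\partial_tX$ and $\iint\varphi\,\ep\partial_xX$ are $O(\ep)$. We use this below without further comment.

\vspace{4pt}\noindent
\textbf{Step 2 (The particles at rest).}
Define
\[
\zeta\doteq f_0-\hat s,\qquad \cE\doteq\frac{\zeta^2}{P^{1/2}(P+|\zeta|)},\qquad Y\doteq P^{-1/2}\zeta^2+n\,\cE .
\]
We show that $Y$ is negligible. We have $s-\hat s=\zeta-\delta$, and hence
\[
\ep\,\partial_t\zeta=-q/k-P(\zeta-\delta).
\]
With $\omega=P/(P+|\zeta|)$, this equation and \eqref{eq:relax2} give
\[
\ep\,\partial_t\cE+\Big[\frac P2+\Big(\frac12+\omega\Big)(1+n)\Big]\cE
=\frac{(1+\omega)\,\zeta}{P^{1/2}(P+|\zeta|)}\Big(P\delta-\frac qk\Big).
\]
Since $f_0\le P+|\zeta|$, the right side is at most $6P^{-1/2}|\zeta\delta|+2\delta^2$. Since $|\zeta|\le P+n+|\delta|$, we also have
\[
P^{-1/2}\zeta^2=(P+|\zeta|)\cE\le2(P+n)\cE+P^{-1/2}|\zeta\delta|,
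\]
which yields $Y\le5(P+n)\cE+\delta^2$. By Young's inequality,
\[
\ep\,\partial_t\cE+cY\le C\delta^2
\]
for some $c>0$. As $\cE\le|\zeta|\le P+f_0$, the claim follows.

\vspace{4pt}\noindent
\textbf{Step 3 (Distance to equilibrium).}
Define
\begin{align*}
\Delta&\doteq|\log(f_+/p_+)|+|\log(f_-/p_-)|+|\log(f_0/s)|,\\
\cN&\doteq P^{-1/2}\big[(f_++p_+)(f_-+p_-)+f_0^2\big]\min\{1,\Delta\}^2,\\
W&\doteq f_+p_-+f_-p_+-2s\hat s,\qquad V\doteq\sigma^2-\hat s^2.
\end{align*}
By \eqref{eq:el1}, the theorem follows once $\cN$ is shown to be negligible. In this step we reduce that to an estimate on $W$.

Let $A=\sqrt{f_+p_-}$ and $B=\sqrt{f_-p_+}$, so that $AB=s\sigma$. By \eqref{eq:CS},
\[
W\ge(A-B)^2,\qquad V\ge(\sigma-\hat s)^2.
\]
The number $\sqrt{AB}$ lies between $A$ and $B$, and also between $s$ and $\sigma$. Hence any two of these four numbers differ by at most $|A-B|+|s-\sigma|$. It follows that
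\begin{align*}
S\doteq\sum_\pm(f_\mp+p_\mp)\big(\sqrt{f_\pm}-\sqrt{p_\pm}\big)^2
&=(s-A)^2+(s-B)^2+(\sigma-A)^2+(\sigma-B)^2\\
&\lesssim W+V+(\zeta-\delta)^2.
\end{align*}

Next, $\cN\lesssim P^{-1/2}S+\delta^2$. If one of the first two terms of $\Delta$ is at least $\frac13\min\{1,\Delta\}$, this follows from \eqref{eq:el1} and $f_0^2\le2s^2+2\delta^2$. Otherwise $f_\pm\asymp p_\pm$ and the third term is at least $\frac13\min\{1,\Delta\}$, so that $\cN\lesssim\delta^2$.

Finally, \eqref{eq:relax} and \eqref{eq:relax2} give $\ep\,\partial_tV=P(W-2V)$, and therefore
\[
\ep\,\partial_t(P^{-3/2}V)\le P^{-1/2}\big(W-\tfrac12V\big).
\]
Combining these estimates with Step 2, we obtain
\begin{equation}\label{eq:NW}
\iint\varphi\,\cN\le C\iint\varphi P^{-1/2}W+O(\ep),
\end{equation}
where $C$ is an absolute constant.

\vspace{4pt}\noindent
\textbf{Step 4 (The basic identity).}
From \eqref{eq:adm} and the second equation in \eqref{eq:relax},
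\[
\sum_\pm\ep D_\pm(f_\pm P^{-1/2})=P^{-1/2}\big[2q+W-2s(s-\hat s)\big].
\]
Using the equations for $\zeta$, $\hat s$ and $P$, we deduce
\begin{equation}\label{eq:basic}
\begin{split}
\sum_\pm\ep D_\pm(f_\pm P^{-1/2})-2\ep\,\partial_t(\zeta\hat sP^{-3/2})
={}&P^{-1/2}W+2q\big(P^{-1/2}+k^{-1}\hat sP^{-3/2}\big)\\
&-2P^{-1/2}(\zeta-\delta)(2\zeta-\delta)\\
&+3\zeta\hat sP^{-3/2}(1+n-P).
\end{split}
\end{equation}
The term on the second line is $O(Y+\delta^2)$. If $|\zeta|\ge P$, the last term is $O((P+n)\cE)=O(Y)$. If $|\zeta|\le P$, its square is a constant multiple of
\[
\frac{(P+n)\zeta^2}{P^{3/2}}\cdot\frac{\hat s^2(1+n-P)^2}{P^{3/2}(P+n)}
\lesssim Y\cdot P^{-1/2}\sum_\pm p_\mp\frac{(f_\pm-p_\pm)^2}{f_\pm+p_\pm}\lesssim Y\cN.
\]

We now replace the coefficient of $q$ by a function of $f$ alone. Let
\[
g(a,b)=(1+a+b)^{-1/2}+k^{-1}\sqrt{ab}\,(1+a+b)^{-3/2},
\]
so that $|g|+|ag_a|+|bg_b|\lesssim(1+a+b)^{-1/2}$. We have
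\[
s^2|g(p_+,p_-)-g(f_+,f_-)|^2\lesssim\cN.
\]
Indeed, for $\Delta\le1$ the left side is $O(s^2\Delta^2/P)$. For $\Delta\ge1$ it is bounded by a multiple of
\[
\frac{s^2}P+\frac{s^2}{1+n}\le\frac{2s^2+p_+f_-+p_-f_+}{P}.
\]
Moreover, $s=\hat s+\zeta-\delta$ and \eqref{eq:CS} imply
\[
sP^{-3/2}(\sigma-\hat s)\le P^{-1/2}\big(|\sigma-s|+2|\zeta-\delta|\big)\lesssim(\cN+Y+\delta^2)^{1/2}.
\]
By \eqref{eq:el2}, the right side of \eqref{eq:basic} therefore equals
\[
P^{-1/2}W+2q\,g(f_+,f_-)+O\big((Y+\delta^2)^{1/2}\cN^{1/2}+Y+\delta^2\big).
\]
Test with $\varphi$, and use Young's inequality and \eqref{eq:NW} to absorb $\cN$. The result is
\[
\iint\varphi P^{-1/2}W\le-4\iint\varphi\,q\,g(f_+,f_-)+O(\ep).
\]
This holds for every admissible family. By Proposition~\ref{prop:rev}, $P^{-1/2}W$ is negligible, and by \eqref{eq:NW} so is $\cN$. This proves the theorem.

\vspace{4pt}\noindent
\textbf{Step 5 (A form for later use).}
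We have shown that $\cR\doteq\delta^2+Y+\cN$ is negligible. We also record that
\begin{equation}\label{eq:far}
\cR\gtrsim P^{-1}\Big[(f_++p_+)(f_-+p_-)+f_0^2+n\min\{f_0,f_0^2/P\}\Big]\qquad\text{where }\Delta\ge\tfrac1{10}.
\end{equation}
Only the last term needs proof. If $f_0\le2\hat s$, then $nf_0^2/P\le4(f_+p_-+f_-p_+)$. Otherwise $\zeta\asymp f_0$, and $n\,\cE\asymp nP^{-1/2}\min\{f_0,f_0^2/P\}$. \qed

\section{Uniform bound on the entropy production}\label{sec:production}

\subsection{Tame entropies}\label{sub:tame}
We describe an equilibrium state by the values $(a,b)$ of $(f_+,f_-)$, and write $r=\sqrt{ab}$. Smooth positive solutions of \eqref{eq:E} satisfy $\partial_xa=-\partial_t(a+kr)$ and $\partial_xb=\partial_t(b+kr)$. Thus $\eta$ is an entropy with flux $\phi$ exactly when
\begin{equation}\label{eq:pair}
d\eta=\phi_a\,da-\phi_b\,db+k(\phi_a-\phi_b)\,dr.
\end{equation}
Set
\[
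\mu(r)\doteq\frac r{1+r^2},\qquad \fm(a,b)\doteq\frac1{(a+b)^2}+\frac{\mu(r)}{a+b}.
\]
A function $\phi\in\mathbf{C}^\infty((0,\infty)^2)$ is \emph{tame} if it vanishes for small $a+b$ and
\begin{equation}\label{eq:tame}
|(a\partial_a)^i(b\partial_b)^j\phi|\le C_{ij}\frac{1+r}{a+b}\quad(i,j\ge0),\qquad
|\phi_{ab}|+|a\phi_{aab}|+|b\phi_{abb}|\le C\fm .
\end{equation}
An entropy pair $(\eta,\phi)$ is \emph{tame} if $\phi$ is tame and $\eta$ is bounded. Constants in this section may depend on these functions.

\subsection{Proof of Theorem~\ref{thm:production}}
We first treat fluxes supported away from the axis $a=0$, without requiring that they belong to an entropy pair. The last step combines two of them.

\vspace{4pt}\noindent
\textbf{Step 1 (One-sided fluxes).}
Fix $c_0\in(0,1]$. Call a tame function $\phi$ \emph{one-sided} if it is supported in $\{a\ge c_0,\ b\le2a\}$, and extend it by zero to $a\le0$. Define
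\[
\psi\doteq\phi_a-\phi_b,\qquad \cA(a,r)\doteq2\int_0^a\phi_a(a',r^2/a')\,da'.
\]
The function $\cA$ is supported in $\{a\ge c_0,\ r^2\le2a^2\}$, and $\cA_{ar}=4(r/a)\phi_{ab}$. On the respective supports, \eqref{eq:tame} gives
\begin{equation}\label{eq:b1}
|\phi_a|\lesssim\frac{1+r}{a^2}\lesssim\frac1{1+a+b},\quad
|\phi_{aa}|\lesssim\frac1{(1+a+b)^2},\quad |\psi_a|\lesssim\fm,\quad
|\cA_{ar}|+|r\cA_{arr}|\lesssim\frac1{a^2}.
\end{equation}
For fixed $b$ we have $a^{-1}\mu(\sqrt{ab})=2\partial_a\arctan\sqrt{ab}$. Integrating \eqref{eq:b1} in $a$ from the edge of the support, we obtain
\begin{equation}\label{eq:b2}
|\psi|\lesssim\frac1{1+b},\qquad|\cA|\lesssim1,\qquad|\cA_r|+|r\cA_{rr}|\lesssim\frac1{1+r}.
\end{equation}
In particular, $\phi$ and $\cA$ are bounded and Lipschitz.

Choose a smooth function $\chi$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Put
\[
\tilde a\doteq P-1-f_-=p_++p_--f_-,\qquad y\doteq f_0^2/p_+,
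\]
and define
\begin{align*}
\Pi&\doteq\ep\,\partial_t\big[\chi(p_-/p_+)\cA(p_+,f_0)\big]-\ep D_-\big[\phi(\tilde a,f_-)\big],\\
\Gamma(f)&\doteq\psi(f_+,f_-)-k^{-1}\cA_r(f_+,f_0).
\end{align*}
Each variable in $\Pi$ is differentiated only in a direction for which \eqref{eq:relax} or \eqref{eq:adm} provides an equation. Explicitly,
\begin{equation}\label{eq:Pi}
\begin{split}
\Pi={}&\cA(p_+,f_0)\,\ep\partial_t\chi+2P(f_+-p_+)\big[\chi\phi_a(p_+,y)-\phi_a(\tilde a,f_-)\big]\\
&+q\big[\psi(\tilde a,f_-)-k^{-1}\chi\cA_r(p_+,f_0)\big].
\end{split}
\end{equation}
Steps 2--4 prove that
\begin{equation}\label{eq:claim}
\Pi-q\,\Gamma(f)\quad\text{is negligible.}
\end{equation}
We argue separately outside and inside the set $\Omega\doteq\{p_+\ge c_0/2,\ p_-\le3p_+\}$.

\vspace{4pt}\noindent
\textbf{Step 2 (Estimate outside $\Omega$).}
We show that $|\Pi|+|q\,\Gamma(f)|\lesssim\cR$ outside $\Omega$.

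Suppose first that $\Delta\le\frac1{10}$. Then all terms vanish. Indeed, $f_+\le e^{1/10}p_+$, and each of the ratios $y/p_+$, $f_-/f_+$ and $f_0^2/f_+^2$ is at least $e^{-1/5}p_-/p_+$. Since $2e^{1/5}<3$, the support conditions dispose of every term not involving $\tilde a$. Furthermore, $f_-\ge0.9p_-$ and $\tilde a\le p_++0.1p_-$. So the conditions $f_-\le2\tilde a$ and $\tilde a\ge c_0$ would force $p_-\le3p_+$ and $c_0\le1.3p_+$, which places the point in $\Omega$.

Now suppose that $\Delta\ge\frac1{10}$. Outside $\Omega$ we have $1+p_-\gtrsim P$, so \eqref{eq:far} gives
\[
\cR\gtrsim\min\{f_++p_+,\ s^2+f_0^2\}.
\]
By \eqref{eq:b2}, both occurrences of $\psi$ satisfy $s^2\psi^2\lesssim\min\{s^2,f_+\}$. Both occurrences of $\cA_r$ satisfy $f_0^2\cA_r^2\lesssim\min\{f_0^2,1\}$, and they vanish unless $f_++p_+\ge c_0$. By \eqref{eq:el2}, all terms containing $q$ are $O(\cR)$.

The remaining terms containing $\chi$ vanish unless $p_+\ge c_0$ and $3p_+\le p_-\le4p_+$. In that case $p_\pm\asymp P$, and these terms are $O(n+P)=O(\cR)$ by \eqref{eq:far}.

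Finally, if $\phi_a(\tilde a,f_-)\ne0$, then $p_++p_-\ge c_0$, and hence $p_-\gtrsim P$. Since $|\phi_a(\tilde a,f_-)|\lesssim1/P$, the corresponding term is $O(f_++p_+)=O(\cR)$.

\vspace{4pt}\noindent
\textbf{Step 3 (Estimate inside $\Omega$).}
In $\Omega$ we have $\chi=1$, $\chi'=0$ and $p_+\asymp P$. Define
\[
\tilde s\doteq\sqrt{p_+f_-},\qquad
\cK\doteq\Big(\frac{s^2}{\tilde s^2}-1\Big)\int_{\tilde s}^{f_0}2r\mu(r)\,dr .
\]
For a mean value $\bar\mu\in[0,\frac12]$ of $\mu$,
\begin{equation}\label{eq:Ksign}
\cK=\bar\mu\Big(\frac{s^2}{\tilde s^2}-1\Big)(f_0^2-\tilde s^2)
=\bar\mu\Big[\Big(\frac{f_0s}{\tilde s}-\tilde s\Big)^2-\delta^2\Big]\ge-\delta^2.
\end{equation}
By \eqref{eq:Pi}, $\Pi-q\,\Gamma(f)=J_0+J_1+q(J_2+J_3)$, where
\begin{align*}
J_0&=2P(f_+-p_+)\int_{f_-}^y\phi_{ab}(p_+,b)\,db,\\
J_1&=2P(f_+-p_+)\big[\phi_a(p_+,f_-)-\phi_a(\tilde a,f_-)\big],\\
J_2&=\psi(\tilde a,f_-)-\psi(p_+,f_-),\\
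J_3&=\psi(p_+,f_-)-\psi(f_+,f_-)+k^{-1}\big[\cA_r(f_+,f_0)-\cA_r(p_+,f_0)\big].
\end{align*}

For $a$ between $\tilde a$ and $p_+$ we have $1+a+f_-\gtrsim P$. Also $|\tilde a-p_+|=|f_--p_-|$. Therefore
\[
|J_1|\lesssim P^{-1}|f_+-p_+|\,|f_--p_-|\lesssim\cN.
\]
Similarly, $|J_2|\lesssim\min\{|f_--p_-|/P,\ (1+f_-)^{-1}\}$. For $\Delta\ge\frac1{10}$ this gives
\[
s^2J_2^2\lesssim f_+(f_-+p_-)/P\lesssim\cN.
\]
For $\Delta\le\frac1{10}$ we use $|f_--p_-|\lesssim f_-\Delta$, together with the bound $b\,\fm\lesssim(1+a+b)^{-1}$ on the support of $\phi$. These give $|J_2|\lesssim\Delta/P$, and again $s^2J_2^2\lesssim\cN$.

Integration of \eqref{eq:b1} in $a$ yields $|J_3|\lesssim\alpha_0+\alpha$, where
\[
\alpha_0=\big|(1+p_+)^{-1}-(1+f_+)^{-1}\big|,\qquad\alpha=|\arctan s-\arctan\tilde s|.
\]
The quantity $s^2\alpha_0^2$ is $O(s^2\Delta^2/P)$ if $\Delta\le1$, and $O(s^2/P+f_-)$ if $\Delta\ge1$. In both cases it is $O(\cN)$. We claim that
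\begin{equation}\label{eq:alpha}
s^2\alpha^2\lesssim|\cK|+\delta^2.
\end{equation}
If $|\log(f_0/s)|\ge\alpha$, then $s^2\alpha^2\lesssim\delta^2$. Otherwise $f_0\asymp s$, and $|\arctan f_0-\arctan s|\le\alpha/2$ because $\mu\le\frac12$. In that case
\[
|\cK|\gtrsim\Big|\frac{s^2}{\tilde s^2}-1\Big|\min\{s,\tilde s\}^2\alpha
=s^2\Big(1-\frac{\min\{s,\tilde s\}^2}{\max\{s,\tilde s\}^2}\Big)\alpha\gtrsim s^2\alpha^2.
\]
This proves \eqref{eq:alpha}. Since $J_2$ and $J_3$ are bounded, \eqref{eq:el2} gives
\begin{equation}\label{eq:inside}
\Pi-q\,\Gamma(f)=J_0+O\big(\cR+|\delta||\cK|^{1/2}\big)\qquad\text{in }\Omega.
\end{equation}

To handle $J_0$, put $\fm_0(a,b)\doteq\min\{a^{-2},(ar)^{-1}\}$. Then
\begin{align}
P(f_+-p_+)\int_{f_-}^y\frac{\mu(\sqrt{p_+b})}{p_+}\,db&=\frac P{p_+}\,\cK,\label{eq:main}\\
P|f_+-p_+|\,\Big|\int_{f_-}^y\fm_0(p_+,b)\,db\Big|&\lesssim\cR.\label{eq:rest}
\end{align}
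The identity \eqref{eq:main} is the substitution $r=\sqrt{p_+b}$. For $\Delta\le\frac1{10}$, the left side of \eqref{eq:rest} is $O(f_-\Delta^2)=O(\cN)$. For $\Delta\ge\frac1{10}$, we use $a^2\int_0^b\fm_0(a,b')\,db'\le\min\{b,2\sqrt{ab}\}$ to bound it by a multiple of
\[
P^{-1}(f_++p_+)\big(f_-+\min\{f_0,f_0^2/P\}\big).
\]
This is $O(\cR)$ by \eqref{eq:far}.

Every one-sided $\phi$ satisfies $|\phi_{ab}|\lesssim\mu(r)/a+\fm_0$. Hence $|J_0|\lesssim|\cK|+\cR$ in $\Omega$. To prove \eqref{eq:claim}, it remains to show that $\mathbf 1_\Omega|\cK|$ is negligible.

\vspace{4pt}\noindent
\textbf{Step 4 (The bound on $\cK$).}
We apply the preceding steps to a flux for which $J_0$ has a sign up to negligible terms. Let
\[
H(u)=-2\int_0^u\operatorname{arccot}\sqrt{u'}\,du'.
\]
Then $uH''(u)=\mu(\sqrt u)$, so $\partial_a\partial_b[H(ab)/a]=\mu(r)/a$. Moreover, for all $j\ge0$,
\[
|(u\partial_u)^jH|\lesssim\sqrt u,\qquad|(u\partial_u)^jH'|\lesssim(1+\sqrt u)^{-1}.
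\]
Choose a smooth $\vartheta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[2,\infty)$. Choose a smooth $\vartheta_0$ equal to $0$ on $[0,c_0]$ and to $1$ on $[2c_0,\infty)$. Set
\[
\phi^*(a,b)=\vartheta_0(a)\,\vartheta(b/a)\,H(ab)/a.
\]
The terms of $\phi^*_{ab}$ in which a cutoff is differentiated are supported where $a\asymp1$ and $b\lesssim1$, or where $a\asymp b\gtrsim1$. They are $O(a^{-2})$, as are their images under $a\partial_a$ and $b\partial_b$. Thus $\phi^*$ is tame and one-sided. Where $a\ge c_0/2$ and the product of the cutoffs differs from $1$, we have $\mu(r)/a\lesssim\fm_0$. Therefore
\[
\phi^*_{ab}=\mu(r)/a+O(\fm_0)\qquad\text{for }a\ge c_0/2.
\]

By \eqref{eq:main} and \eqref{eq:rest}, this flux has $J_0=2(P/p_+)\cK+O(\cR)$ in $\Omega$. By \eqref{eq:Ksign}, $\cK\ge|\cK|-2\delta^2$. Combining these facts with \eqref{eq:inside} and Step 2, we obtain
\[
\mathbf 1_\Omega|\cK|\le\Pi^*-q\,\Gamma^*(f)+C\cR,
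\]
where $\Pi^*$ and $\Gamma^*$ are associated with $\phi^*$. Now $\Pi^*$ is $\ep$ times the divergence of a bounded field, so $\iint\varphi\,\Pi^*=O(\ep)$. Proposition~\ref{prop:rev} shows that $\mathbf 1_\Omega|\cK|$ is negligible. This proves \eqref{eq:claim} for every one-sided $\phi$.

\vspace{4pt}\noindent
\textbf{Step 5 (Combining the two sides).}
Let $(\eta,\phi)$ be a tame entropy pair. Define
\[
\phi^+(a,b)=\vartheta(b/a)\phi(a,b),\qquad\phi^-(a,b)=-\big(1-\vartheta(a/b)\big)\phi(b,a).
\]
These functions are tame and one-sided for a suitable $c_0$, and $\phi(a,b)=\phi^+(a,b)-\phi^-(b,a)$. Let $\cA^\pm$ and $\Gamma^\pm$ be the associated functions from Step 1, and put
\[
\Gamma(f)=\Gamma^+(f_+,f_0,f_-)+\Gamma^-(f_-,f_0,f_+).
\]
On the quadrant, with $r=\sqrt{ab}$, consider the bounded function
\[
G\doteq\cA^+(a,r)+\cA^-(b,r)-\phi^+(a,b)-\phi^-(b,a)-\eta(a,b).
\]
The definition of $\cA^\pm$ and \eqref{eq:pair} give $dG=-k\,\Gamma(a,r,b)\,dr$. Since the level sets of $r$ are connected, $G$ depends only on $r$, and
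\begin{equation}\label{eq:G}
G'(r)=-k\,\Gamma(a,r,b)\qquad\text{whenever }ab=r^2.
\end{equation}
Taking $a=b=r$ and using \eqref{eq:tame}, \eqref{eq:b1} and \eqref{eq:b2}, we find $|G'|+|rG''|\lesssim1$.

With $\be_\pm\doteq(1,\pm1)$, define
\begin{align*}
\mathbf E\doteq{}&\Big[\chi(p_-/p_+)\cA^+(p_+,f_0)+\chi(p_+/p_-)\cA^-(p_-,f_0)-G(f_0)\Big](1,0)\\
&-\phi^+(P-1-f_-,f_-)\,\be_--\phi^-(P-1-f_+,f_+)\,\be_+ .
\end{align*}
The functions $\phi^\pm$, $\cA^\pm$ and $G$ are bounded and Lipschitz, and $\cA^\pm$ vanishes when its first argument is below $c_0$. So $\mathbf E$ extends to a bounded continuous map on $[0,\infty)^5$. It equals $(\eta,\phi)(f_+,f_-)$ when $p_\pm=f_\pm$ and $f_0=s$.

The equations are invariant under $x\mapsto-x$ combined with the exchange of the indices $\pm$. Applying \eqref{eq:claim} and its mirror image, we see that
\[
\ep\operatorname{div}_{t,x}\mathbf E-q\big[\Gamma(f)+k^{-1}G'(f_0)\big]
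\]
is negligible. The bracket is bounded and uniformly Lipschitz in $\log f_0$. By \eqref{eq:G} it vanishes at $f_0=s$. Its product with $q$ is therefore $O(|q|\min\{1,|\log(f_0/s)|\})=O(\delta^2)$. Hence $\ep\operatorname{div}_{t,x}\mathbf E$ is negligible. \qed

\subsection{Discussion}

\begin{remark}
In \cite{DHSS}, monotonicity of the relaxation term makes the total variation decrease. Its counterpart here is \eqref{eq:Ksign}. When $Q=0$, the factors $f_+-p_+$ and $f_0^2-p_+f_-$ have the same sign, however far $p_+$ is from $f_+$. This is why no smallness is needed.
\end{remark}

\begin{remark}
The H-theorem controls $\delta$ but says nothing directly about $f_\pm-p_\pm$. Recovering missing dissipation from the transport terms is the principle behind the compensating functions of Shizuta and Kawashima \cite{SK}. The identity \eqref{eq:basic}, used in both time directions, is a nonlinear version of that principle.
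\end{remark}

\section{Convergence to a weak solution}\label{sec:limit}

\subsection{Two families of tame entropies}
We construct entropies from characteristic data, as in Serre \cite{Serre86}. Their high-frequency expansion is of the kind introduced by Lax \cite{Lax} and used by DiPerna \cite{DiPerna}. What is needed in addition is uniformity on the whole quadrant.

Let $v=\frac12\log(a/b)$. For smooth positive solutions, \eqref{eq:E} is equivalent to
\[
\partial_x\log r=-\partial_tv+k\sinh v\,\partial_t\log r,\qquad
\partial_xv=-(1+k\cosh v)\,\partial_t\log r.
\]
The characteristic speeds are $\lambda_i=1/\tau_i$, where $\tau_1(v)<-1$ and $\tau_2(v)>1$ are the roots of
\begin{equation}\label{eq:tau}
\tau^2+k\tau\sinh v-1-k\cosh v=0.
\end{equation}
The Riemann invariants
\[
z\doteq\log r+\int_0^v\lambda_1\,dv',\qquad w\doteq\log r+\int_0^v\lambda_2\,dv'
\]
are transported with speeds $\lambda_1$ and $\lambda_2$, respectively. Hence \eqref{eq:pair} is equivalent to $\phi_z=\lambda_1\eta_z$ and $\phi_w=\lambda_2\eta_w$. For $X,X'\in\R^2$ we write $X\wedge X'=X_1X_2'-X_2X_1'$.

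\begin{proposition}\label{prop:ent}
To each $h\in\mathbf{C}^\infty_{\mathrm c}(\R)$ there corresponds, linearly, a tame entropy pair $E_h=(\eta,\phi)$ with the following properties.
\begin{enumerate}
\item[(i)] $\sup|E_h|\le C(\|h\|_\infty+\|h\|_1)$, with $C$ independent of $h$.
\item[(ii)] The continuous extension of $E_h$ vanishes on $\{b=0\}$. On $\{a=0,\ b>0\}$ it equals $c_1h(\log b+c_2)\,\be_-$, for fixed constants $c_1>0$ and $c_2$.
\item[(iii)] There are bounded functions $E^0,E^1:(0,\infty)^2\to\R^2$ with $E^0\wedge E^1>0$ such that the following holds. If $g\in\mathbf{C}^\infty_{\mathrm c}(\R)$, and $F(z)=g(z)\sin jz$ or $F(z)=g(z)\cos jz$, then
\[
E_{F'}=F'(z)E^0+F(z)E^1+O(1/j)\qquad\text{uniformly on }(0,\infty)^2\text{ as }j\to\infty.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1 (Coefficients).}
Differentiating \eqref{eq:tau} gives
\[
(2\tau+k\sinh v)\frac{d\tau}{dv}=-k(\tau\cosh v-\sinh v),
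\]
so both roots have negative derivative. Also $\tau_1(-v)=-\tau_2(v)$. For large $v$, the functions $e^{-v}\tau_1$ and $e^{2v}(\tau_2-1)$ are convergent power series in $e^{-v}$, with constant terms $-k/2$ and $2$.

It follows that $\xi\doteq w-z$ is an odd increasing function of $v$, and that $\xi-v$ is a convergent power series in $e^{-|v|}$ near each end. Thus $(z,w)$ maps the quadrant diffeomorphically onto $\R^2$, and
\begin{equation}\label{eq:sizes}
e^z\asymp r,\quad e^w\asymp a\quad\text{for }v\ge0;\qquad\quad e^z\asymp b,\quad e^w\asymp r\quad\text{for }v\le0.
\end{equation}
We regard $\tau_i$ as functions of $\xi$ and define
\[
\beta=\frac1{\tau_2-\tau_1},\qquad\kappa_i=-\beta\tau_i'>0,\qquad B(\xi)=\exp\int_\xi^\infty\kappa_2,\qquad K=\kappa_1B.
\]
The expansions give $\kappa_2(\xi)=\kappa_1(-\xi)$, $\kappa_2=1+O(e^{\xi})$ as $\xi\to-\infty$, and
\[
\beta\asymp e^{-|\xi|}\asymp\frac r{a+b},\qquad\kappa_1\asymp\min\{1,e^{3\xi}\},\qquad B\asymp1+e^{-\xi},\qquad K\asymp\min\{1,e^{2\xi}\}.
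\]
Every derivative of each of these functions is bounded by a multiple of the function itself. We also note that $(\beta B)'=-\kappa_1\beta B$.

\vspace{4pt}\noindent
\textbf{Step 2 (Construction).}
Put $u_i=\eta-\tau_i\phi$, so that
\begin{equation}\label{eq:inv}
\eta=\beta(\tau_2u_1-\tau_1u_2),\qquad\phi=\beta(u_1-u_2).
\end{equation}
The matrix of this linear map is bounded and has determinant $-\beta$. The entropy equations become
\[
\partial_zu_1=\kappa_1(u_2-u_1),\qquad\partial_wu_2=\kappa_2(u_1-u_2).
\]
The second equation is solved by $u_2=\cM u_1+h(z)B(\xi)$, where
\[
(\cM u)(z,w)=\int_{-\infty}^w\kappa_2(w'-z)\frac{B(w-z)}{B(w'-z)}\,u(z,w')\,dw'.
\]
This is an average with respect to a probability measure. The first equation then reads
\begin{equation}\label{eq:ode}
\partial_zu_1=\kappa_1(\cM u_1-u_1)+h(z)K(\xi).
\end{equation}
We solve \eqref{eq:ode} as a linear differential equation in the space of bounded continuous functions of $w$, with $u_1=0$ for $z\le z_0\doteq\min\operatorname{supp}h$.

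For a constant $C\ge\sup\kappa_1$, the operator $\kappa_1\cM+C-\kappa_1$ is positive and has norm $C$. Moreover, $\cM u(z,w)$ only involves values at $w'\le w$. Hence the homogeneous equation does not increase the supremum norm on any half-line $w'\le w$. Duhamel's formula gives
\begin{equation}\label{eq:u1}
|u_1|+|\cM u_1|\le C\|h\|_1\min\{1,e^{2(w-z_0)}\}.
\end{equation}
The image of $(0,B)$ under \eqref{eq:inv} is the bounded vector
\[
E^0\doteq-\beta B\,(\tau_1,1),
\]
so (i) follows. As $b\to0$ with $a$ bounded, $z\to-\infty$. As $a\to0$ with $b>0$ fixed, $w\to-\infty$, $z\to\log b+c_2$ and $E^0\to c_1\be_-$. Together with \eqref{eq:u1}, this proves (ii).

\vspace{4pt}\noindent
\textbf{Step 3 (Tameness).}
The construction commutes with translations along the diagonal of the $(z,w)$-plane. Therefore applying $\partial_z+\partial_w$ to $u_1$ or $\cM u_1$ amounts to replacing $h$ by $h'$. In addition, $\partial_zu_1$ is given by \eqref{eq:ode}, and $\partial_w\cM u_1=\kappa_2(u_1-\cM u_1)$. By induction, $u_1$ and $\cM u_1$ are smooth, and all their derivatives are $O(\min\{1,e^{2w}\})$ and vanish for $z\le z_0$.

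The operators $a\partial_a$ and $b\partial_b$ equal $\frac12(1\pm\lambda_1)\partial_z+\frac12(1\pm\lambda_2)\partial_w$. Their coefficients are bounded with all derivatives. Now
\[
\phi=\beta(u_1-\cM u_1)-h(z)\beta B.
\]
By \eqref{eq:sizes}, the first term and all its images under $(a\partial_a)^i(b\partial_b)^j$ are bounded by multiples of
\[
\frac r{a+b}\min\{1,r^2\}\asymp ab\,\frac{\mu(r)}{a+b}.
\]
This implies \eqref{eq:tame} for that term. The same bound holds for the second term where $v\ge0$.

Where $v\le0$, the second term is supported in $\{a\le b\asymp1\}$, and it is bounded with all its images under $(a\partial_a)^i(b\partial_b)^j$. Since $1+\lambda_1=O(e^{2\xi})$ and $(\beta B)'=O(e^{3\xi})$, the images with $i\ge1$ are $O(e^{2\xi})=O(a)$. As $\fm\asymp1$ on this set, \eqref{eq:tame} holds there as well.

\vspace{4pt}\noindent
\textbf{Step 4 (High frequencies).}
For a function $X(\xi)$, let $\mathcal LX=X'+\kappa_1(\cM X-X)$. This is again a function of $\xi$, and both $\mathcal LK$ and $\mathcal L^2K$ are bounded.

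Take $h=F'$ and let $F_1(z)=\int_{-\infty}^zF=O(1/j)$. Then $u_1-FK$ solves \eqref{eq:ode} with the source $F\mathcal LK$ in place of $hK$. Likewise, $u_1-FK-F_1\mathcal LK$ solves it with the source $F_1\mathcal L^2K$. Hence $u_1-FK=O(1/j)$ for $z\le\max\operatorname{supp}g$. The bound persists for larger $z$, where $u_1-FK$ solves the homogeneous equation. Thus
\[
(u_1,u_2)=F'(z)\,(0,B)+F(z)\,(K,\cM K)+O(1/j).
\]
Let $E^1$ be the image of $(K,\cM K)$ under \eqref{eq:inv}. Then $E^0\wedge E^1=\beta BK>0$, which proves (iii).
\end{proof}

The second family is obtained by reflection. If $E_h=(\eta,\phi)$, we put $E^*_h(a,b)\doteq(\eta,-\phi)(b,a)$. It has the same properties after exchanging $a$ with $b$, $z$ with $w$, and $\be_-$ with $\be_+$, except that the wedge product in (iii) is negative.

\subsection{Reduction of the Young measure}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
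By Section~\ref{sub:H}, we may assume that the solutions are regular.

\vspace{4pt}\noindent
\textbf{Step 1 (The Young measure).}
By \eqref{eq:H}, the family $f^\ep$ is equi-integrable on bounded subsets of $[0,\infty)\times\R$. By Theorem~\ref{thm:relax}, the family $p^\ep$ is equi-integrable on compact subsets of $(0,\infty)\times\R$. A subsequence of $(f^\ep,p^\ep)$ therefore generates a family of probability measures $\nu=\nu_{t,x}$ on $[0,\infty)^5$. These represent the weak limits of all continuous functions of at most linear growth. We write $\av{\cdot}$ for integration against $\nu$, and in Steps 1--4 we let $(f,p)$ denote the coordinates on $[0,\infty)^5$.

By \eqref{eq:H} and Theorem~\ref{thm:relax}, for almost every $(t,x)$ we have
\begin{equation}\label{eq:supp}
f_0=\sqrt{f_+f_-},\qquad(f_\mp+p_\mp)(f_\pm-p_\pm)=0\qquad\nu\text{-almost everywhere}.
\end{equation}
Since $f^\ep_\pm-p^\ep_\pm=\frac\ep2D_\mp\log P^\ep$ tends to zero in distributions,
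\begin{equation}\label{eq:means}
\av{f_\pm}=\av{p_\pm}.
\end{equation}

We use the following standard consequence of Murat's lemma and the div-curl lemma \cite{Tartar79,Dafermos}. Suppose that two sequences of planar vector fields converge weakly-$*$ in $\mathbf{L}^\infty$ and that their divergences are bounded in $\Lloc$. Then their wedge product converges weakly-$*$ to the wedge product of the limits.

Our aim is to show that, for almost every $(t,x)$,
\begin{equation}\label{eq:goal}
\av{f_+}>0\text{ and }\av{f_-}>0\quad\Longrightarrow\quad\nu\text{ is a Dirac mass}.
\end{equation}
In Steps 2--4 we consider points where both means are positive.

\vspace{4pt}\noindent
\textbf{Step 2 (Elimination of the averages).}
Let $g(P,f_-)\ge0$ be a $\mathbf{C}^1$ function with compact support in $\{f_->P-1\}$, and put $g^\ep=g(P^\ep,f^\ep_-)$. On this support $P\asymp f_-\asymp1$ and $\Delta\gtrsim1$. By \eqref{eq:relax}, there we have
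\[
|\ep D_-g^\ep|\lesssim f_+^\ep+p_+^\ep+|Q|\lesssim\cN.
\]
So $D_-g^\ep$ is bounded in $\Lloc$.

Define $\Phi^\ep$ by $\partial_x\Phi^\ep=f^\ep_++kf^\ep_0$, $\partial_t\Phi^\ep=-f^\ep_+$ and $\Phi^\ep(0,0)=0$. By \eqref{eq:H}, these functions are locally equicontinuous in $x$, locally uniformly in $t$. Since $\partial_t\Phi^\ep\le0\le D_+\Phi^\ep$,
\[
\Phi^\ep(t,x-\tau)\le\Phi^\ep(t+\tau,x)\le\Phi^\ep(t,x)\qquad(\tau\ge0).
\]
So they are also equicontinuous in $t$. Along a subsequence, $\Phi^\ep\to\Phi$ locally uniformly, with $D_-\Phi=-\av{2f_++kf_0}$.

For a test function $\varphi$ and a mollification $\tilde\Phi$ of $\Phi$, integration by parts gives
\[
\Big|\iint\varphi\,g^\ep D_-(\Phi^\ep-\tilde\Phi)\Big|\le C\sup_{\operatorname{supp}\varphi}|\Phi^\ep-\tilde\Phi|,
\]
with $C$ independent of $\ep$ and $\tilde\Phi$. Let $\ep\to0$ and then $\tilde\Phi\to\Phi$. We obtain
\[
\av{g\,(2f_++kf_0)}=\av g\,\av{2f_++kf_0}\qquad\text{almost everywhere}.
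\]
If $g\ne0$, then $f_-\ne p_-$, and \eqref{eq:supp} forces $f_+=f_0=0$. So the left side vanishes, and $\av g=0$.

Using countably many $g$, we conclude that $f_-\le p_++p_-$ holds $\nu$-almost everywhere. By \eqref{eq:supp} this improves to $f_-\le p_-$, and by \eqref{eq:means} to $f_-=p_-$. By symmetry, $f_+=p_+$ as well.

We may now regard $\nu$ as a measure on the closed quadrant of equilibrium states $(a,b)$. Theorem~\ref{thm:production} and the div-curl lemma give
\begin{equation}\label{eq:comm}
\av{E\wedge E'}=\av E\wedge\av{E'}\qquad\text{for all }E,E'\in\{E_h,\ E_h^*:h\in\mathbf{C}^\infty_{\mathrm c}(\R)\}.
\end{equation}
The exceptional null set of points $(t,x)$ can be chosen independently of $E$ and $E'$, by Proposition~\ref{prop:ent}(i) and separability. By Proposition~\ref{prop:ent}(ii), each product $E\wedge E'$ vanishes on both axes.

\vspace{4pt}\noindent
\textbf{Step 3 (The open quadrant).}
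Let $g,\tilde g\in\mathbf{C}^\infty_{\mathrm c}(\R)$ have disjoint supports. Let $E_1,\dots,E_4$ be the pairs $E_{F'}$ associated with
\[
F=g\sin jz,\quad g\cos jz,\quad\tilde g\sin jz,\quad\tilde g\cos jz,
\]
and put $\omega_{il}=\av{E_i\wedge E_l}$. Let $\nu'$ be the restriction of $\nu$ to the open quadrant, multiplied by the positive density $E^0\wedge E^1$. Proposition~\ref{prop:ent}(iii) gives
\[
\omega_{12}=j\int g(z)^2d\nu'+O(1),\qquad\omega_{34}=j\int\tilde g(z)^2d\nu'+O(1),
\]
while $\omega_{13},\omega_{14},\omega_{23},\omega_{24}$ are $O(1)$. By \eqref{eq:comm}, the $\omega_{il}$ are the wedge products of four vectors in the plane. Hence
\[
\omega_{12}\omega_{34}=\omega_{13}\omega_{24}-\omega_{14}\omega_{23}.
\]
Letting $j\to\infty$, we see that one of the two integrals is zero. Since $g$ and $\tilde g$ are arbitrary, $\nu'$ is carried by a single level set of $z$. The second family gives the same conclusion for $w$. Thus the restriction of $\nu$ to the open quadrant is a mass $c\in[0,1]$ at a single point $U$.

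\vspace{4pt}\noindent
\textbf{Step 4 (The axes).}
Suppose that $c=0$. Then $\nu$ charges both open half-axes, because both means are positive. For a suitable $h\ge0$, the vectors $\av{E_h}$ and $\av{E^*_h}$ are positive multiples of $\be_-$ and $\be_+$. This contradicts \eqref{eq:comm}, whose left side is zero. Hence $c>0$, and \eqref{eq:comm} reads
\begin{equation}\label{eq:comm2}
c\,E(U)\wedge E'(U)=\av E\wedge\av{E'}.
\end{equation}

By Proposition~\ref{prop:ent}(iii), the values $E(U)$ of each family fill $\R^2$. Choose two pairs whose values at $U$ form a basis. By \eqref{eq:comm2}, their means also form a basis. Taking $E'$ in \eqref{eq:comm2} to be each of these two pairs, we find a matrix $\mathsf T$ such that
\[
\av E=\mathsf TE(U)\quad\text{for every $E$ in either family},\qquad\det\mathsf T=c.
\]
The vector $(\mathsf T-cI)E(U)$ is the contribution of the axes to $\av E$. It lies in $\R\be_-$ for the first family and in $\R\be_+$ for the second. So the range of $\mathsf T-cI$ lies in both lines, and $\mathsf T=cI$. Then $c^2=c$, so $c=1$. This proves \eqref{eq:goal}.

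\vspace{4pt}\noindent
\textbf{Step 5 (Passage to the limit).}
If one of the means $\av{f_\pm}$ is zero, then that coordinate vanishes $\nu$-almost everywhere, and by \eqref{eq:supp} so does $f_0$. Together with \eqref{eq:goal}, this shows that for almost every $(t,x)$ the $f_0$-marginal of $\nu$ is a Dirac mass and
\[
\av{f_0}=\sqrt{\av{f_+}\av{f_-}}.
\]
The $f_\pm$-marginal is a Dirac mass unless $\av{f_\pm}>0=\av{f_\mp}$.

Let $f$ now denote the weak limit of $f^\ep$. A Dirac marginal gives local convergence in measure, and equi-integrability upgrades this to convergence in $\mathbf{L}^1$. This proves (i). The two conservation laws are linear in $f^\ep$, so they pass to the weak limit together with their initial data. This proves (ii). Finally, integrate \eqref{eq:H} against a nonnegative function of $t$ and use the weak lower semicontinuity of convex integrals. This gives (iii).
\end{proof}

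\section{Concluding remarks}\label{sec:final}

We have derived the Euler system \eqref{eq:E} from the Broadwell model, globally in time, with a local entropy bound as the only uniform hypothesis. The relaxation system \eqref{eq:relax} takes the place of the gradient estimates available for viscous approximations. By truncating the data, Theorem~\ref{thm:limit} also yields a global weak solution of \eqref{eq:E} for all nonnegative data of locally finite entropy.

The local entropy inequality
\[
\partial_t\cH(f)+\partial_x\big(\ell(f_+)-\ell(f_-)\big)\le0
\]
follows from Theorem~\ref{thm:limit} in any open set where $\cH(f^\ep)$ is equi-integrable and the single-beam states occupy a null set. We have not shown that these two conditions always hold, even for fixed positive bounded data. Convergence of the whole sequence would follow from a uniqueness theorem for large solutions of \eqref{eq:E} in a class containing our limits, and we know of none.

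The derivation of \eqref{eq:relax} uses only a conservation law with a nonnegative flux, so the same average can be defined for other one-dimensional kinetic models. For models that also conserve energy independently, the limit is a system of three equations with few entropies, and the argument of Section~\ref{sec:limit} would have to be replaced.

\end{document}
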